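\documentclass[oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bA}{\mathbf{A}}

\title[Unstable algebras and finite groups]{Noetherian unstable algebras are quotients of the cohomology of finite groups}
\author{Claude}
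\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected Noetherian unstable algebra $R$ over the mod $p$ Steenrod algebra is a quotient of the mod $p$ cohomology ring of a finite group. If $R$ is the cohomology of a space, then it is even a retract of such a ring. We also prove two converses to classical theorems. The Evens--Venkov finiteness condition characterizes the images of restriction maps between finite groups, and every $R$ is the quotient of the equivariant cohomology of a finite complex by a nilpotent ideal. We explain what these results say about centers, discrete groups, fusion systems, and modular invariant theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $H_G^*$ be the mod $p$ cohomology ring of a finite group $G$. The first general theorem about this ring is due to Evens and Venkov \cite{Eve61,Ven59}.
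\begin{thm}[Evens, Venkov]\label{thm:ev}
The $\F_p$-algebra $H_G^*$ is finitely generated. If $G_0\le G$, then $H_{G_0}^*$ is a finitely generated module over the image of the restriction map $H_G^*\to H_{G_0}^*$.
\end{thm}
Together with the Steenrod operations, this makes $H_G^*$ a connected Noetherian unstable algebra. Many theorems about $H_G^*$ have turned out to hold for all such algebras. Rector \cite{Rec84} and Broto--Zarati \cite{BZ88} showed this for Quillen's description of the spectrum \cite{Qui71}. Dwyer and Wilkerson \cite{DW92} used Lannes' $T$-functor to define centers and centralizers. Heard then extended the depth theorem of Duflot \cite{Duf81} and the detection theorem of Carlson \cite{Car95} to this setting \cite{Hea19}, and afterwards, under a technical hypothesis, Kuhn's bounds on nilpotence \cite{Hea20}.

This work rests on an analogy between Noetherian unstable algebras and finite groups, and one can ask how far apart the two really are. At first sight they are very far apart. The algebras include the cohomology of all finite complexes, all modular rings of invariants, and many algebras which are not the cohomology of any space. Our main theorem says that finite groups nevertheless account for all of them.

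\begin{thm*}[Corollary \ref{cor:quotient} and Theorem \ref{thm:retract}]
Let $R$ be a connected Noetherian unstable algebra.
\begin{enumerate}
\item There is a finite group $G$ and a surjection of unstable algebras $H_G^*\to R$.
\item The unstable algebra $R$ is a retract of the cohomology of a finite group if and only if it is a retract of the cohomology of a space.
\end{enumerate}
\end{thm*}

Thus the connected Noetherian unstable algebras are exactly the rings $H_G^*/I$, where $I$ is a proper ideal closed under Steenrod operations. One can view this as a Cohen structure theorem in which finite group cohomology replaces regular local rings. By part (2), the cohomology ring of any connected finite complex, of $BE_8$, or of $GL_n(\Z)$ is a retract of $H_G^*$ for some finite $G$. These statements hold in all degrees at once, and respect both products and Steenrod operations.

We in fact prove a relative form of (1), in which a finite morphism of unstable algebras is covered by a restriction map (Theorem \ref{thm:relative}). A special case is a converse to Theorem \ref{thm:ev}.

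\begin{thm*}[Corollary \ref{cor:ev}]
Let $G_0$ be a finite group. An unstable subalgebra $R\subseteq H_{G_0}^*$ is the image of restriction from a finite group containing $G_0$ if and only if $H_{G_0}^*$ is a finitely generated $R$-module.
\end{thm*}

Our last theorem concerns Steenrod's problem of realizing unstable algebras by spaces. There are deep obstructions to this, such as the Hopf invariant one theorem \cite{Ada60}, and very few polynomial algebras can be realized \cite{AG08}. All obstructions disappear once nilpotent elements are allowed.

\begin{thm*}[Theorem \ref{thm:nil}]
Let $R$ be a connected Noetherian unstable algebra. There is a finite group $G$, a connected finite $G$-CW complex $X$, and a surjection of unstable algebras $H_G^*(X)\to R$ whose kernel is a nilpotent ideal. In particular, if $R$ is reduced, then $R\cong H_G^*(X)/\sqrt{0}$.
\end{thm*}

Quillen's theorem \cite{Qui71} describes $H_G^*(X)$ up to $F$-isomorphism. The theorem above is a converse which determines the ring modulo its nilradical exactly, and not only up to $F$-isomorphism.

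The closest earlier results that we know of use infinite groups. Kan and Thurston \cite{KT76} showed that every connected space has the homology of a discrete group; see \cite{BDH80,Lea13} for refinements. Leary, Schuster, and Yagita \cite{LSY97} realized certain subrings of the cohomology of a finite $p$-group, those defined by stability conditions, as images of restriction from virtually free groups. Park \cite{Par16} realized fusion systems inside finite groups. On the algebraic side, unstable algebras are described up to $F$-isomorphism in \cite{AW80,Rec84,HLS93}. These results do not produce a finite group from an arbitrary unstable algebra.

The proof has two steps. Choose generators of $R$, and let $K$ be the corresponding product of Eilenberg--Mac Lane spaces. We first construct a chain of finite groups $G_i$ with compatible maps $BG_i\to K$, such that the homology of the centralizers in $G_i$ converges to that of the mapping spaces $\Map(BE,K)$. The construction combines the mitosis argument of Baumslag, Dyer, and Heller \cite{BDH80} with the goodness of virtually free groups \cite{Ser97}, and is organized like Hall's construction of a universal locally finite group \cite{Hal59}. Any one $G_i$ is only controlled in a bounded range of degrees. The second step removes the bound, using the theorem of Henn, Lannes, and Schwartz \cite{HLS95} that a Noetherian unstable algebra is detected by the low degree cohomology of its centralizers. This is the same detection theorem that underlies Heard's proof of Carlson's theorem.

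We obtain no useful bound on the order of $G$. Since depth is not preserved by quotients, our results also do not give a formula for the depth of $H_G^*$.

\subsection*{Organization}
Section \ref{sec:T} recalls the $T$-functor and gives a criterion for extending morphisms into a Noetherian unstable algebra. The finite groups are constructed in Section \ref{sec:groups}. The main theorems are proved in Section \ref{sec:main}, and Section \ref{sec:examples} contains examples.

\section{Unstable algebras and the \texorpdfstring{$T$}{T}-functor}\label{sec:T}
\subsection{Components of the \texorpdfstring{$T$}{T}-functor}
The prime $p$ is arbitrary, homology and cohomology have coefficients in $\F_p$ unless others are shown, and $E$ always denotes an elementary abelian $p$-group. We write $\cU$ and $\cK$ for the categories of unstable modules and unstable algebras; see \cite{Sch94}. An unstable algebra $R$ is \emph{Noetherian} if it is finitely generated as an algebra, and \emph{connected} if $R^0=\F_p$. A morphism $R\to S$ is \emph{finite} if it makes $S$ a finitely generated $R$-module. We write $R\text{-}\cU$ for the category of unstable modules with a compatible $R$-module structure, and $R_{fg}\text{-}\cU$ for the subcategory of finitely generated $R$-modules. If $M\in\cU$, then $M^{<n}$ is the quotient of $M$ by its elements of degree at least $n$. This is an unstable algebra if $M$ is one.

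Lannes' functor $T_E$ is left adjoint to $H_E^*\otimes-$, both on $\cU$ and on $\cK$. It is exact and preserves tensor products \cite{Lan92}. For $A\in\cK$, the characters of the $p$-Boolean algebra $T_E^0A$ correspond to the $\cK$-morphisms $g\colon A\to H_E^*$. We call $A$ \emph{admissible} if there are only finitely many such $g$ for each $E$; for example, Noetherian unstable algebras are admissible. In this case the primitive idempotents of $T_E^0A$ give a natural splitting
\[
T_EM=\bigoplus_g T_E(M;g),\qquad M\in A\text{-}\cU,
\]
and each $T_E(-;g)$ is exact. If $B$ is an unstable algebra under $A$, then $T_E(B;g)$ is an unstable algebra and a direct factor of $T_EB$. If $q\colon A\to R$ is surjective, $M\in R\text{-}\cU$, and $f\colon R\to H_E^*$ is a $\cK$-morphism, then $T_E(M;fq)=T_E(M;f)$, because $f$ is determined by $fq$.

A space is \emph{$\pi$-finite} if it has finitely many components, each with finitely many non-zero homotopy groups, all of them finite. It is \emph{$p$-finite} if these groups are $p$-groups. We use the following computations; see \cite{Lan92,DS90,Mor96} for (1), and \cite[I.5]{HLS95} or \cite[Section 4.1]{Hea19} for (2).

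\begin{thm}[Lannes]\label{thm:lannes}\leavevmode
\begin{enumerate}
\item If $Z$ is a connected $p$-finite space, or the classifying space of a finite group, then the natural map $T_EH^*(Z)\to H^*\Map(BE,Z)$ is an isomorphism. In particular, homotopy classes of maps $BE\to Z$ correspond to $\cK$-morphisms $H^*(Z)\to H_E^*$, and $H^*(Z)$ is admissible.
\item If $G$ is a finite group, $E\le G$, and $X$ is a finite $G$-CW complex, then
\[
T_E(H_G^*(X);\res_{G,E})\cong H^*_{C_G(E)}(X^E),
\]
naturally in $X$.
\end{enumerate}
\end{thm}

\subsection{Extending morphisms}
Let $R$ be a Noetherian unstable algebra. Rector's category $\bA_R$ has as objects the pairs $(E,f)$, where $f\colon R\to H_E^*$ is a finite $\cK$-morphism. It has finitely many isomorphism classes of objects \cite{Rec84}, and products over $\bA_R$ will be taken over a set of representatives. For $M\in R\text{-}\cU$, the adjoints of the projections $T_EM\to T_E(M;f)^{<n}$ define a map
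\[
\lambda_n\colon M\longrightarrow \Lambda_n(M)=\prod_{(E,f)\in\bA_R}H_E^*\otimes T_E(M;f)^{<n}.
\]
For $M=R$ this is a morphism of unstable algebras. The next result is \cite[Theorem I.4.9]{HLS95}, in the form given in \cite[Theorem 1.10]{Hen96} and \cite[Section 3.3]{Hea19}.

\begin{thm}[Henn--Lannes--Schwartz]\label{thm:hls}
If $M\in R_{fg}\text{-}\cU$, then $\lambda_n$ is a monomorphism in $R_{fg}\text{-}\cU$ for all sufficiently large $n$.
\end{thm}

For the rest of this section we fix a surjection $q\colon A\to R$ in $\cK$, with $A$ admissible and $R$ Noetherian.

\begin{defn}
A morphism $B'\to B$ of unstable algebras under $A$ is \emph{$n$-small} if, for every $(E,f)\in\bA_R$, the image of $T_E(B';fq)\to T_E(B;fq)$ is contained in the image of $T_E(A;fq)$ in degrees less than $n$.
\end{defn}

\begin{lem}\label{lem:vanish}
For each $M\in R_{fg}\text{-}\cU$ there is an integer $n$ with the following property. If $u\colon B'\to B$ is $n$-small, and $\delta\colon B\to M$ is a morphism in $A\text{-}\cU$ with $\delta(1)=0$, then $\delta u=0$.
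\end{lem}
\begin{proof}
Choose $n$ so that $\lambda_n$ is injective on $M$. The $(E,f)$-component of $\lambda_n\delta u$ is adjoint to the composite
\[
T_EB'\longrightarrow T_E(B';fq)\longrightarrow T_E(B;fq)\longrightarrow T_E(M;f)^{<n}.
\]
Since $\delta$ is $A$-linear and $\delta(1)=0$, it vanishes on the image of $A$. The last map therefore vanishes on the image of $T_E(A;fq)$. The composite is zero because $u$ is $n$-small, and so $\lambda_n\delta u=0$.
\end{proof}

Applying the lemma to the cokernel of $\lambda_n$, we obtain the criterion that we need.

\begin{prop}\label{prop:extend}
There is an integer $n$, depending only on $R$, with the following property. Let $B_2\to B_1\to B_0$ be two $n$-small morphisms of unstable algebras under $A$. Suppose that $T_E(A;fq)\to T_E(B_0;fq)$ is injective in degrees less than $n$ for all $(E,f)\in\bA_R$. Then $q$ factors as $A\to B_2\to R$ in $\cK$.
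\end{prop}
\begin{proof}
Choose $m$ so that $\lambda_m\colon R\to\Lambda_m(R)$ is injective. Its cokernel $M$ lies in $R_{fg}\text{-}\cU$. Choose $n\ge m$ so that $\lambda_n$ is injective on $M$; then Lemma \ref{lem:vanish} holds for $M$ and $n$.

Fix $(E,f)\in\bA_R$. By assumption, $T_E(A;fq)^{<m}$ is an unstable subalgebra of $T_E(B_0;fq)^{<m}$, and it contains the image of $T_E(B_1;fq)^{<m}$. This gives a $\cK$-morphism
\[
r\colon T_E(B_1;fq)^{<m}\longrightarrow T_E(A;fq)^{<m}
\]
which is left inverse to the structure map. The composite
\[
T_EB_1\longrightarrow T_E(B_1;fq)^{<m}\xrightarrow{\ r\ }T_E(A;fq)^{<m}\longrightarrow T_E(R;f)^{<m}
\]
is adjoint to a $\cK$-morphism $B_1\to H_E^*\otimes T_E(R;f)^{<m}$. Together these define a $\cK$-morphism $\psi\colon B_1\to\Lambda_m(R)$. As $r$ is a left inverse, the restriction of $\psi$ to $A$ is $\lambda_mq$.

It follows that the composite $\delta\colon B_1\to\Lambda_m(R)\to M$ is a morphism in $A\text{-}\cU$ with $\delta(1)=0$. By Lemma \ref{lem:vanish} it vanishes on the image of $B_2$. Thus $B_2\to B_1\to\Lambda_m(R)$ takes values in $\lambda_m(R)\cong R$, and this is the required factorization.
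\end{proof}

\section{Finite groups over a \texorpdfstring{$\pi$}{pi}-finite space}\label{sec:groups}
In this section $K$ is a connected $\pi$-finite space. If $Y$ and $Y'$ are spaces over $K$, we write $\Map_K(Y,Y')$ for the homotopy fiber of $\Map(Y,Y')\to\Map(Y,K)$ over the structure map of $Y$. A \emph{map over $K$} is a point of this space, that is, a map together with a homotopy. Homotopy colimits of spaces over $K$ are formed on the underlying spaces. If $Z$ is any space and $Y$ is a space over $K$, we regard $Z\times Y$ as a space over $K$ through the projection to $Y$.

A \emph{finite group over $K$} is a finite group $G$ with a map $\phi\colon BG\to K$. An \emph{extension} of it is a finite group $G'$ over $K$ together with a map $BG\to BG'$ over $K$ which is injective on fundamental groups. We then regard $G$ as a subgroup of $G'$.

\subsection{Two lemmas on finite groups}
The first lemma is the mitosis argument of \cite{BDH80}, carried out in symmetric groups.

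\begin{lem}\label{lem:mitosis}
For each finite group $Q$ and each $j\ge0$, there is a finite group $Q'\ge Q$ such that $H_k(Q)\to H_k(Q')$ is zero for $1\le k\le j$.
\end{lem}
\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Suppose that $Q\le P$ has the property for $j-1$. Let $\mu\colon P\times P\to Q'=\Sym(P\times P)$ be the regular representation. Let $i_1,i_2,\Delta\colon P\to P\times P$ be the two inclusions and the diagonal. The homomorphisms $\mu i_1$, $\mu i_2$ and $\mu\Delta$ define free actions of $P$ on the same finite set. They are therefore conjugate, and induce the same map $\nu$ on homology.

Let $z\in H_j(P)$ be in the image of $H_j(Q)$. By naturality of the coproduct and the choice of $P$, we have $\Delta_*z=z\otimes1+1\otimes z$. Applying $\mu_*$ gives $\nu(z)=2\nu(z)$, so $\nu(z)=0$. Hence the embedding $\mu i_1|_Q$ has the property for $j$.
\end{proof}

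The second lemma allows us to form amalgams over $K$ without leaving the class of finite groups. It is a standard consequence of goodness; compare \cite{AM69}.

\begin{lem}\label{lem:amalgam}
Let $Y$ be the total space of a finite connected graph of classifying spaces of finite groups, with edge maps injective on fundamental groups. Suppose that $Y$ is a space over $K$. Then there is a finite group $G$ over $K$, and a map $Y\to BG$ over $K$ which is injective on each vertex group.
\end{lem}
\begin{proof}
We have $Y\simeq B\Gamma$, where $\Gamma$ is finitely generated and virtually free, and the vertex groups embed in $\Gamma$ \cite[II.2.6]{Ser80}. Such a group is residually finite. It is also good \cite[I.2.6]{Ser97}: for each finite $\Gamma$-module $M$, inflation gives an isomorphism
\[
\colim_N H^*(\Gamma/N;M)\cong H^*(\Gamma;M),
\]
where $N$ runs through the normal subgroups of finite index that act trivially on $M$.

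Let $K_n$ be the $n$-th Postnikov section of $K$, and $\psi_n\colon Y\to K_n$ the structure map. Choose a normal subgroup $N$ of finite index which meets the vertex groups trivially and maps trivially to $\pi_1K$. Then $\psi_1$ factors through $B(\Gamma/N)$. We show by induction that $\psi_n$ factors through $B(\Gamma/N)$ up to homotopy, after shrinking $N$.

Suppose that $\psi_{n-1}$ factors through $\phi\colon B(\Gamma/N)\to K_{n-1}$. The obstruction to lifting $\phi$ to $K_n$ lies in $H^{n+1}(\Gamma/N;\pi_nK)$. It vanishes on $\Gamma$, since $\psi_n$ exists, and hence it vanishes after shrinking $N$. Choose a lift. Its pullback to $Y$ differs from $\psi_n$ by a class in $H^n(\Gamma;\pi_nK)$. After shrinking $N$ again, this class comes from $\Gamma/N$, and we use it to correct the lift. This completes the induction. As $K=K_n$ for large $n$, the lemma follows.
\end{proof}

\subsection{The homology of centralizers}
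Let $V$ be a finite group. We call a map $f\colon BV\to K$ \emph{faithful} if its restriction to $BV'$ is not null-homotopic for any non-trivial subgroup $V'\le V$. The trivial group always gives a faithful map. For $G$ a finite group over $K$, put
\[
L_f(G)=\Map_K(BV,BG),
\]
where $BV$ is a space over $K$ by means of $f$. If $f$ is faithful, then every point of $L_f(G)$ induces an injective homomorphism $V\to G$, since $f$ is null-homotopic on the kernel.

\begin{prop}\label{prop:step}
Let $G$ be a finite group over $K$, and let $f\colon BV\to K$ be faithful. Each of the following can be achieved by a suitable extension $G'$ of $G$.
\begin{enumerate}
\item The space $L_f(G')$ is non-empty.
\item Two given points of $L_f(G)$ lie in the same component of $L_f(G')$.
\item A given class $\rho_*(y)\in H_j(L_f(G))$ maps to zero in $H_j(L_f(G'))$. Here $j\ge1$, $Q$ is a finite group, $\rho\colon BQ\to L_f(G)$ is a map, and $y\in H_j(Q)$.
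\end{enumerate}
\end{prop}
\begin{proof}
In each case we construct a graph of spaces $Y$ as in Lemma \ref{lem:amalgam}, and a map over $K$ from $BG$ to a vertex space which is injective on fundamental groups. We check the assertion with $\Map_K(BV,Y)$ in place of $L_f(G')$. Composing with the map $Y\to BG'$ given by the lemma then proves the proposition.

For (1), join $BG$ and $BV$ by an interval. The maps to $K$ extend over the interval because $K$ is connected.

For (2), the two points are maps $BV\to BG$ over $K$, both injective on fundamental groups. Let $Y$ be their homotopy coequalizer. The two composites $BV\to Y$ are homotopic over $K$.

For (3), use Lemma \ref{lem:mitosis} to choose an embedding $Q\le Q'$ such that $\iota\colon BQ\to BQ'$ is zero on $H_k$ for $1\le k\le j$. The map $\rho$ is adjoint to a map $\rho^\flat\colon BQ\times BV\to BG$ over $K$. Let $Y$ be the homotopy pushout of the following maps over $K$:
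\[
BQ'\times BG\xleftarrow{\ u\ }BQ\times BV\xrightarrow{\ \iota\times1\ }BQ'\times BV,
\qquad u(a,b)=(\iota(a),\rho^\flat(a,b)).
\]
Clearly $\iota\times1$ is injective on fundamental groups. The kernel of $u$ on fundamental groups is contained in $1\times V$, and it is trivial because $f$ is faithful. We map $BG$ to $Y$ as $\{*\}\times BG$.

Let $w\colon BQ\to\Map_K(BV,Y)$ be adjoint to the map $BQ\times BV\to Y$. The right leg of the pushout shows that $w$ factors through $\iota$ up to homotopy, so $w_*(y)=0$. The left leg shows that $w$ is homotopic to the composite
\[
BQ\xrightarrow{\ (\iota,\rho)\ }BQ'\times L_f(G)\longrightarrow\Map_K(BV,BQ'\times BG)\longrightarrow\Map_K(BV,Y).
\]
By the K\"unneth theorem and the choice of $Q'$, we have $(\iota,\rho)_*(y)=1\otimes\rho_*(y)$. Therefore $w_*(y)$ is the image of $\rho_*(y)$ under $L_f(G)\to\Map_K(BV,Y)$, and this image is zero.
\end{proof}

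Let $\Map(BV,K)_f$ be the component of $f$, and let $\Map(BV,BG)_f$ be its preimage in $\Map(BV,BG)$. For faithful $f$, the latter is a finite disjoint union of classifying spaces of centralizers of subgroups isomorphic to $V$.

\begin{thm}\label{thm:chain}
Let $K$ be a connected $\pi$-finite space and $G_0$ a finite group over $K$. There is a sequence of extensions $G_0\le G_1\le G_2\le\cdots$ over $K$ such that, for every finite group $V$ and every faithful $f\colon BV\to K$, the map
\[
\colim_i H_*(\Map(BV,BG_i)_f)\longrightarrow H_*(\Map(BV,K)_f)
\]
is an isomorphism.
\end{thm}
\begin{proof}
Call a space \emph{$n$-truncated} if its homotopy groups vanish above degree $n$. Consider the following statement.
\begin{itemize}
\item[$(S_n)$] Every homology class of a connected $n$-truncated $\pi$-finite space $Z$ is in the image of $H_*(Q)\to H_*(Z)$, for some finite group $Q$ and some map $BQ\to Z$.
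\end{itemize}
Statement $(S_1)$ is trivial. For $n\ge2$, we show that $(S_{n-1})$ implies the theorem for $n$-truncated $K$. The case $G_0=V=1$ of the theorem then gives $(S_n)$, and the result follows by induction.

So let $K$ be $n$-truncated with $n\ge 2$, and assume $(S_{n-1})$. For any finite group $G$ over $K$ there is a fiber sequence
\[
L_f(G)\longrightarrow\Map(BV,BG)_f\longrightarrow\Map(BV,K)_f.
\]
By obstruction theory the base is $\pi$-finite and $n$-truncated, and the total space is $\pi$-finite and $1$-truncated. Hence $L_f(G)$ is $\pi$-finite and $(n-1)$-truncated. Applying $(S_{n-1})$ to its components, we see that its homology in positive degrees is spanned by classes $\rho_*(y)$ as in Proposition \ref{prop:step}(3). Thus any given class of positive degree can be killed by an extension of $G$.

There are countably many faithful pairs $(V,f)$ up to isomorphism and homotopy. Each $L_f(G)$ has finitely many components and countably many homology classes. Using Proposition \ref{prop:step} and a diagonal enumeration, we can therefore choose the $G_i$ so that, for each faithful $f$:
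\begin{itemize}
\item some $L_f(G_i)$ is non-empty;
\item any two components of $L_f(G_i)$ are joined at a later stage;
\item each homology class of positive degree in $L_f(G_i)$ dies at a later stage.
\end{itemize}
The telescope of the spaces $L_f(G_i)$ then has the homology of a point. It is the homotopy fiber of the map from the telescope of the spaces $\Map(BV,BG_i)_f$ to $\Map(BV,K)_f$. By the Serre spectral sequence, this map is a homology isomorphism.
\end{proof}

\begin{rem}
The case $V=1$ is a Kan--Thurston theorem for the locally finite group $\bigcup_iG_i$. By itself it says nothing about the cohomology of a fixed $G_i$ in high degrees. For that we need the simultaneous statement for centralizers.
\end{rem}

\section{Quotients and retracts}\label{sec:main}
\subsection{Quotients}
All of our main results follow from the next theorem.

\begin{thm}\label{thm:factor}
Let $K$ be a connected $p$-finite space, and $q\colon H^*(K)\to R$ a surjection onto a Noetherian unstable algebra. Suppose given a finite group $(G_0,\phi_0)$ over $K$, a finite $\cK$-morphism $h\colon R\to S$, and a $\cK$-morphism $\theta_0\colon H_{G_0}^*\to S$ with $\theta_0\phi_0^*=hq$. Then there is an extension $(G,\phi)$ of $G_0$ and a $\cK$-morphism $\theta\colon H_G^*\to R$ such that
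\[
\theta\phi^*=q\qquad\text{and}\qquad h\theta=\theta_0\res_{G,G_0}.
\]
\end{thm}
\begin{proof}
Let $G_0\le G_1\le\cdots$ be given by Theorem \ref{thm:chain}. Put $A=H^*(K)$, which is admissible. Each $H_{G_i}^*$ is an unstable algebra under $A$.

Let $(E,f)\in\bA_R$. By Theorem \ref{thm:lannes}(1), the morphism $fq$ is induced by a map $\bar f\colon BE\to K$. For each non-trivial subgroup $E'\le E$, the infinite-dimensional algebra $H_{E'}^*$ is finite over $A$, so the restriction of $\bar f$ to $BE'$ is not null-homotopic. Thus $\bar f$ is faithful. By Theorem \ref{thm:lannes}(1) again, the map $T_E(A;fq)\to T_E(H_{G_i}^*;fq)$ is dual to
\[
\alpha_i\colon H_*(\Map(BE,BG_i)_{\bar f})\longrightarrow H_*(\Map(BE,K)_{\bar f}),
\]
compatibly in $i$. Both sides are finite-dimensional in each degree, and the $\alpha_i$ give an isomorphism in the colimit.

Fix $n$. In degrees less than $n$, the map $\alpha_i$ is therefore surjective for large $i$, and for each $i$ its kernel dies at some later stage $j$. Since $\bA_R$ has finitely many isomorphism classes, these choices can be made uniformly in $(E,f)$. Dualizing, we obtain the following for every $n$.
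\begin{itemize}
\item[(a)] For large $i$, the maps $T_E(A;fq)\to T_E(H_{G_i}^*;fq)$ are injective in degrees less than $n$, for all $(E,f)\in\bA_R$.
\item[(b)] For each $i$ there is a $j\ge i$ such that $H_{G_j}^*\to H_{G_i}^*$ is $n$-small.
\end{itemize}
Take $n$ as in Proposition \ref{prop:extend}. Using (a) once and (b) twice, we find an index $i$ and a $\cK$-morphism $\theta_i\colon H_{G_i}^*\to R$ extending $q$.

The two $\cK$-morphisms $h\theta_i$ and $\theta_0\res_{G_i,G_0}$ from $H_{G_i}^*$ to $S$ both restrict to $hq$ on $A$. Their difference $\delta$ is therefore a morphism in $A\text{-}\cU$ with $\delta(1)=0$. Since $h$ is finite, we have $S\in R_{fg}\text{-}\cU$. By Lemma \ref{lem:vanish} and (b), there is a $j\ge i$ with $\delta\res_{G_j,G_i}=0$. Take $G=G_j$ and $\theta=\theta_i\res_{G_j,G_i}$.
\end{proof}

\begin{thm}\label{thm:relative}
Let $h\colon R\to S$ be a finite morphism of connected Noetherian unstable algebras. Let $G_0$ be a finite group and $\theta_0\colon H_{G_0}^*\to S$ a surjection in $\cK$. Then there is a finite group $G\ge G_0$ and a surjection $\theta\colon H_G^*\to R$ in $\cK$ making the following diagram commute:
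\[
\begin{tikzcd}
H_G^*\arrow[r,two heads,"\theta"]\arrow[d,"\res_{G,G_0}"'] & R\arrow[d,"h"]\\
H_{G_0}^*\arrow[r,two heads,"\theta_0"'] & S.
\end{tikzcd}
\]
\end{thm}
\begin{proof}
Choose homogeneous algebra generators $x_1,\dots,x_a$ of $R$ of positive degree, and let $K=\prod_iK(\F_p,|x_i|)$. Then $H^*(K)$ is the free unstable algebra on the fundamental classes, so the $x_i$ define a surjection $q\colon H^*(K)\to R$. Lift each $h(x_i)$ to $H_{G_0}^*$. These lifts define a map $\phi_0\colon BG_0\to K$ with $\theta_0\phi_0^*=hq$. Now apply Theorem \ref{thm:factor}. The map $\theta$ is surjective because $q$ is.
\end{proof}

\begin{cor}\label{cor:quotient}
An unstable algebra is connected and Noetherian if and only if it is isomorphic to $H_G^*/I$, for some finite group $G$ and some proper homogeneous ideal $I$ closed under Steenrod operations.
\end{cor}
\begin{proof}
One direction is Theorem \ref{thm:ev}. For the other, apply Theorem \ref{thm:relative} with $G_0=1$ and $S=\F_p$.
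\end{proof}

\begin{cor}\label{cor:ev}
Let $G_0$ be a finite group and $R\subseteq H_{G_0}^*$ an unstable subalgebra. Then $R$ is the image of $\res_{G,G_0}$ for some finite group $G\ge G_0$ if and only if $H_{G_0}^*$ is a finitely generated $R$-module.
\end{cor}
\begin{proof}
The condition is necessary by Theorem \ref{thm:ev}. Conversely, suppose that it holds. The ideal $R^{>0}H_{G_0}^*$ has finite codimension, and is generated by finitely many homogeneous elements of $R^{>0}$. Thus $H_{G_0}^*$ is finite over the subalgebra that they generate, and hence so is $R$. So $R$ is Noetherian. Apply Theorem \ref{thm:relative} with $h$ the inclusion and $\theta_0$ the identity of $H_{G_0}^*$.
\end{proof}

\begin{rem}
The group in Corollary \ref{cor:quotient} cannot in general be a $p$-group. If $R$ is a quotient of the cohomology of a finite $p$-group, then all automorphism groups in $\bA_R$ are $p$-groups. This fails for $R=\F_2[s,t]^{GL_2(\F_2)}$ with $|s|=|t|=1$.
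\end{rem}

\subsection{Retracts}
To split the surjection $\theta$, we choose $K$ so that it records the relations of $R$ as well as its generators.

\begin{thm}\label{thm:retract}
A connected Noetherian unstable algebra $R$ is a retract in $\cK$ of the cohomology of a finite group if and only if it is a retract in $\cK$ of the cohomology of a space.
\end{thm}
\begin{proof}
Only one direction requires proof. Suppose that $R\xrightarrow{s}H^*(X)\xrightarrow{r}R$ is the identity, where we may assume that $X$ is a CW complex. Choose a minimal set of homogeneous algebra generators $x_1,\dots,x_a$ of $R$. Let $K_0=\prod_iK(\F_p,|x_i|)$, with fundamental classes $\iota_i$, and let $q_0\colon H^*(K_0)\to R$ send $\iota_i$ to $x_i$. By minimality, $q_0$ is bijective in degrees at most $1$.

We claim that $\ker q_0$ is generated, as an ideal closed under Steenrod operations, by finitely many homogeneous elements $y_1,\dots,y_b$. First take a finite set of defining relations for the algebra $R$, written as polynomials in the $\iota_i$. Next, for each $i$, only finitely many of the operations $\sigma=\beta,P^k$ (or $\sigma=\Sq^k$ if $p=2$) are non-zero on $\iota_i$. For each of them take an element $\sigma\iota_i-w(\iota_1,\dots,\iota_a)$, where $w$ is a polynomial with $\sigma x_i=w(x_1,\dots,x_a)$. By the Cartan formula, the quotient of $H^*(K_0)$ by the invariant ideal generated by all of these elements is generated as an algebra by the $\iota_i$. They satisfy the defining relations of $R$, so this quotient is $R$. This proves the claim.

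Discarding zero elements, we have $|y_j|\ge2$ for all $j$. The homotopy fiber $K$ of
\[
(y_1,\dots,y_b)\colon K_0\longrightarrow\prod_jK(\F_p,|y_j|)
\]
is therefore connected and $p$-finite. The map $H^*(K_0)\to H^*(K)$ kills the $y_j$, and so factors as $tq_0$ for a $\cK$-morphism $t\colon R\to H^*(K)$.

The classes $s(x_i)$ define a map $X\to K_0$ inducing $sq_0$. It pulls each $y_j$ back to zero, so it lifts to a map $g\colon X\to K$, and $g^*t=s$. Put $q=rg^*$. Then $qt$ is the identity of $R$, and in particular $q$ is surjective. Theorem \ref{thm:factor}, with $G_0=1$ and $S=\F_p$, gives a finite group $G$ and a factorization $q=\theta\phi^*$. The composite
\[
R\xrightarrow{\ \phi^*t\ }H_G^*\xrightarrow{\ \theta\ }R
\]
is the identity.
\end{proof}

\begin{ex}\label{ex:hopf}
The surjection in Corollary \ref{cor:quotient} cannot always be split. Let $R=\F_2[x]$ with $|x|=16$, and suppose that $R\xrightarrow{s}H^*(X)\xrightarrow{r}R$ is the identity. Then $\Sq^ks(x)=0$ for $0<k<16$. By Adams' theorem \cite{Ada60}, the class $s(x)^2=\Sq^{16}s(x)$ is a sum of Steenrod operations applied to classes of degree strictly between $16$ and $32$. These classes are killed by $r$, giving the contradiction $x^2=0$.
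\end{ex}

\subsection{Realization modulo nilpotents}
The kernel of $H_G^*\to R$ cannot be nilpotent in general. For example, $H_G^*$ has positive Krull dimension unless it is $\F_p$, whereas $R$ may be finite. We now remove the unwanted elementary abelian subgroups by letting $G$ act on a finite complex.

\begin{thm}\label{thm:nil}
Let $R$ be a connected Noetherian unstable algebra. There is a finite group $G$, a connected finite $G$-CW complex $X$, and a surjection $H_G^*(X)\to R$ in $\cK$ whose kernel is a nilpotent ideal. One can take $X$ to be a $G$-simplicial complex whose isotropy groups are elementary abelian $p$-groups.
\end{thm}
\begin{proof}
By Corollary \ref{cor:quotient} there is a surjection $\theta\colon H_G^*\to R$. Let $\cF$ be the set of elementary abelian $p$-subgroups $E\le G$ such that $\res_{G,E}$ factors through $\theta$. This set contains the trivial group, and is closed under conjugation and passage to subgroups. If $(E,f)\in\bA_R$, then $f\theta$ is induced by a homomorphism $E\to G$, which is injective because $f\theta$ is finite. Up to isomorphism, the objects of $\bA_R$ are therefore the pairs $(E,f)$ with $E\in\cF$ and $f\theta=\res_{G,E}$.

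Let $n\ge1$ be as in Proposition \ref{prop:extend}. Let $X$ be the join of $n+2$ copies of the finite $G$-set $\coprod_{E\in\cF}G/E$. For a subgroup $E\le G$, the fixed point set $X^E$ is the join of the fixed point sets of the factors. It is $n$-connected if $E\in\cF$, and empty otherwise.

Put $B=H_G^*(X)$. For $(E,f)$ as above, Theorem \ref{thm:lannes}(2) identifies $T_E(H_G^*;f\theta)\to T_E(B;f\theta)$ with
\[
H^*_{C_G(E)}\longrightarrow H^*_{C_G(E)}(X^E).
\]
This is an isomorphism in degrees at most $n$. Apply Proposition \ref{prop:extend} with $A=H_G^*$ and $q=\theta$, taking both morphisms to be the identity of $B$. We obtain a $\cK$-morphism $\tilde\theta\colon B\to R$ extending $\theta$, and it is surjective.

Now let $E\le G$ fix a point $x\in X$. Then $E\in\cF$, so $\res_{G,E}=f\theta$ for some $(E,f)\in\bA_R$. Since $T_E(B;f\theta)$ is connected, there is exactly one $\cK$-morphism $B\to H_E^*$ extending $f\theta$. Both $f\tilde\theta$ and the restriction $H_G^*(X)\to H_E^*(\{x\})$ are such morphisms, so they are equal. An element of $\ker\tilde\theta$ thus restricts to zero for every pair $(E,x)$. It is nilpotent by Quillen's theorem \cite[Theorem 6.2]{Qui71}. As $B$ is Noetherian, $\ker\tilde\theta$ is a nilpotent ideal.
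\end{proof}

\begin{cor}\label{cor:reduced}
A graded algebra with an action of the reduced powers (the Steenrod squares if $p=2$) is isomorphic to $H_G^*(X)/\sqrt0$, for some finite group $G$ and some connected finite $G$-CW complex $X$, if and only if it is a reduced connected Noetherian unstable algebra.
\end{cor}
\begin{proof}
The total reduced power is a ring homomorphism, and so preserves the nilradical. Thus $H_G^*(X)/\sqrt0$ is a reduced connected Noetherian unstable algebra; for odd $p$ it is evenly graded and we let $\beta$ act trivially. Conversely, if $R$ is reduced, then the kernel in Theorem \ref{thm:nil} is the nilradical.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{Spaces and infinite groups}
Theorem \ref{thm:retract} applies to every connected space with finitely generated cohomology. Some familiar cases are collected below; see \cite{Qui71} and \cite[Section 4]{Hea19} for the finite generation statements.

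\begin{cor}
Each of the following is a retract, as an unstable algebra, of the cohomology of a finite group.
\begin{enumerate}
\item The cohomology of a connected finite complex.
\item The Borel cohomology $H_L^*(X)$, for $L$ a compact Lie group and $X$ a connected finite $L$-CW complex.
\item The cohomology of an arithmetic group, or of the classifying space of a Kac--Moody group.
\end{enumerate}
\end{cor}

The simplest instance is that $H^*(S^1)$ is a retract of $H^*_{\Z/p^2}$. Even here the retraction is not induced by a map of spaces in both directions, since every map $B\Z/p^2\to S^1$ is null-homotopic.

The equivariant cohomology in Theorem \ref{thm:nil} can also be replaced by the cohomology of a discrete group.

\begin{cor}
Let $R$ be a connected Noetherian unstable algebra.
\begin{enumerate}
\item There is a group $\Gamma$ of finite virtual cohomological dimension, acting properly and cocompactly on a CAT(0) cubical complex, such that $R$ is the quotient of $H_\Gamma^*$ by a nilpotent ideal.
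\item The algebra $R$ is the quotient by a nilpotent ideal of a retract of the cohomology of a finite group.
\end{enumerate}
\end{cor}
\begin{proof}
Let $G$ and the simplicial complex $X$ be as in Theorem \ref{thm:nil}. Leary \cite[Theorem A]{Lea13} constructs a finite locally CAT(0) cubical complex $T_X$ and a homology isomorphism $T_X\to X$, naturally for simplicial automorphisms of $X$. The Borel construction of $G$ on $T_X$ is aspherical. Its fundamental group $\Gamma$ contains $\pi_1T_X$ with finite index, and acts properly and cocompactly on the universal cover of $T_X$. Moreover, $H_\Gamma^*\cong H_G^*(T_X)\cong H_G^*(X)$. This proves (1). For (2), apply Theorem \ref{thm:retract} to $H_G^*(X)$.
\end{proof}

\subsection{Centers and depth}
A surjection $\theta\colon H_G^*\to R$ turns the dictionary of \cite{DW92,Hea19,Hea20} into a direct comparison. The functor $(E,f)\mapsto(E,f\theta)$ identifies $\bA_R$ with a full subcategory of Quillen's category of $G$ that is closed under passage to subgroups. By exactness of $T_E$, each $T_E(R;f)$ is a quotient of the cohomology of the centralizer $C_G(E)$. The depth of a finitely generated $R$-module equals its depth over $H_G^*$.

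Recall that $(C,g)\in\bA_R$ is \emph{central} if the natural map $R\to T_C(R;g)$ is an isomorphism. If $C$ is a central elementary abelian $p$-subgroup of $G$, then multiplication makes $H_G^*$ an $H_C^*$-comodule. Every algebraic center arises in this way.

\begin{prop}
Let $R$ be a connected Noetherian unstable algebra and $(C,g)\in\bA_R$. Then $(C,g)$ is central if and only if there is a finite group $G$ containing $C$ in its center, and a surjection $\theta\colon H_G^*\to R$ in $\cK$, such that $g\theta=\res_{G,C}$ and $\ker\theta$ is an $H_C^*$-subcomodule.
\end{prop}
\begin{proof}
Suppose that $(C,g)$ is central. Choose a surjection $\theta'\colon H_{G'}^*\to R$. Then $g\theta'$ is induced by an embedding $C\le G'$. Put $G=C_{G'}(C)$. Applying $T_C(-;g\theta')$ to $\theta'$ gives a surjection
\[
\theta\colon H_G^*\longrightarrow T_C(R;g)\cong R.
\]
It respects the natural $H_C^*$-comodule structures on components of the $T$-functor (see \cite[Section 2]{Hea19}), and on $H_G^*$ this is the structure given by multiplication. So $\ker\theta$ is a subcomodule. Composing the two coactions with the augmentations of $H_G^*$ and $R$ gives $\res_{G,C}$ and $g$ respectively. Hence $g\theta=\res_{G,C}$.

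Conversely, given $G$ and $\theta$, the coaction descends to a $\cK$-morphism $R\to H_C^*\otimes R$ whose two projections are $g$ and the identity. This implies that $(C,g)$ is central, by \cite[Proposition 3.4]{DW92}.
\end{proof}

The algebras to which Heard's form of Duflot's theorem applies are thus exactly the Steenrod-invariant quotients of the comodule algebras $H_G^*$ used by Broto and Henn \cite{BH93}.

\subsection{Fusion systems}
The classifying space of a $p$-local compact group has Noetherian cohomology; see \cite[Section 4.3]{Hea19}. This includes $p$-compact groups and saturated fusion systems on finite $p$-groups. Theorem \ref{thm:retract} gives the following, whether or not the fusion system is exotic.

\begin{cor}
The cohomology of a $p$-local compact group is a retract, as an unstable algebra, of the cohomology of a finite group.
\end{cor}

For any fusion system on a finite $p$-group $P$, the ring $H_P^*$ is finite over the subring of stable elements \cite{LSY97}. By Corollary \ref{cor:ev}, this subring is the image of restriction from a finite overgroup of $P$. This particular case can also be deduced from \cite{LSY97} and goodness. Corollary \ref{cor:ev} covers in addition the subalgebras which are not defined by stability conditions. A small example is $\F_2[t^2,t^3]\subset H^*_{\Z/2}$, which is the image of $H^*_{A_4}$.

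\subsection{Invariant theory}
We finish by determining which integral domains occur as images in the cohomology of elementary abelian subgroups.

\begin{cor}
Every connected Noetherian unstable algebra $R$ which is an integral domain is isomorphic to the image of $\res_{G,E}$, for some finite group $G$ and some elementary abelian $p$-subgroup $E\le G$.
\end{cor}
\begin{proof}
The kernel of $R\to\prod_{\bA_R}H_E^*$ consists of nilpotent elements \cite{Rec84,BZ88}, and so is zero. The product is finite and $R$ is a domain, so some $f\colon R\to H_E^*$ is injective. Now apply Corollary \ref{cor:ev}.
\end{proof}

In particular, let $W\le GL(E)$ be any subgroup, and let $\F_p[E]\subseteq H_E^*$ be the polynomial algebra generated by the Bocksteins of the classes of degree one. Then there is a finite group $G\ge E$ for which the image of restriction is exactly $\F_p[E]^W$. Every modular ring of invariants over $\F_p$ is therefore the quotient of the cohomology of a finite group by a prime ideal. The problem of finding the depth of such quotients thus contains the depth problem of modular invariant theory over $\F_p$.

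\end{document}
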